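# Kelley–Meka bounds for all linear systems of complexity one, in the integers and in the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Vy=0$ be a translation-invariant system of linear equations of complexity one. We show that every subset of $\{1,\dots,N\}$, or of the primes up to $N$, of relative density at least $C\exp(-c(\log N/\log\log N)^{1/8})$ contains a solution with distinct coordinates. The constants $c,C$ depend on the system, but the exponent does not. The main new tool is a lower-tail inequality for products of nonnegative matrices.

## 1. Introduction

Let $V$ be an integer $r\times t$ matrix of rank $r$, with $t\ge2$. It is *translation-invariant* if $V\mathbf 1=0$. Let $(\psi_1,\dots,\psi_t)$ be a linear parametrisation of $\ker V$. Following Green and Tao [GT], $V$ has *complexity at most one* if, for each $i$, the forms $\psi_l$ with $l\ne i$ can be split into two classes, neither of which has $\psi_i$ in its span. A solution of $Vy=0$ is *nontrivial* if its coordinates are distinct.

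Henriot [H], building on Helfgott–de Roton [HR] and Shao [Sh], proved that such a system has a nontrivial solution in every subset of the primes up to $N$ of relative density at least $C(\log\log N)^{-1/(25t)}$.

### Previously known results

The strongest later bounds hold for arbitrary subsets of $[N]=\{1,\dots,N\}$. They have the form $C\exp(-c(\log N)^\beta)$, and so apply to the primes with the same exponent $\beta$.

* **General systems.** A recent preprint of OpenAI [O] gives such a bound for $k$-term progressions, with an unspecified exponent $\varepsilon_k>0$. Every sufficiently long progression contains a nontrivial solution of $Vy=0$. This gives $\beta=\varepsilon_k$, where $k\ge t$ depends on $t$ and on the coefficients of $V$. To my knowledge this is the best previous bound covering all systems of complexity one.
* **Binary systems.** Filmus, Hatami, Hosseini and Kelman [FHHK] obtained bounds of this shape when each form involves exactly two variables and no two forms involve the same pair. For $k$ points together with their midpoints, Beker [Bk] obtained $\beta=1/16$. Zhi [Z] improved the dependence on $k$, with the same $\beta$.
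* **Single equations.** For three-term progressions, Kelley and Meka [KM] obtained $\beta=1/12$, Bloom and Sisask [BS] obtained $1/9$, and Raghavan [R] obtained $1/6-o(1)$. For $x+y+z=3w$, Schoen and Sisask [SS] obtained $1/5$.

### New results

**Theorem 1.** *Let $V$ be translation-invariant and of complexity at most one. There is $C=C(V)$ such that, if $A\subseteq[N]$ has size $\alpha N>0$ and $\mathcal L=2+\log(1/\alpha)$, then*
$$\#\{y\in A^t:Vy=0\}\ \ge\ \exp(-C\mathcal L^8\log\mathcal L)\,N^{t-r}.$$

**Corollary 2.** *For such $V$ there are $c,C>0$ with the following property. For $N\ge3$, every subset of $[N]$, or of the primes up to $N$, of relative density at least*
$$C\exp\Big(-c\Big(\frac{\log N}{\log\log N}\Big)^{1/8}\Big)$$
*contains a nontrivial solution of $Vy=0$.*

Thus the unspecified, system-dependent exponent is replaced by $1/8-o(1)$ on the whole class considered by Henriot. The class includes non-binary systems such as
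$$y_1+y_2+y_3=3y_4,\qquad y_1+2y_2+3y_3=6y_5 .$$
For $k$ points and their midpoints, with $k\ge3$ fixed, the exponent improves from $1/16$ to $1/8-o(1)$. We do not improve the records for single equations quoted above. No exponent larger than $1/2$ can hold for the whole class, even in the primes, as one sees by averaging over translates of Behrend's set [Be].

### Method

Call a function *spread* if it has no density increment on a Bohr set of moderate rank. We write the solution count as $\langle f,D\rangle$, where $f$ is a spread multiple of $1_A$ and $D$ is a dual function. Complexity one gives a local factorisation
$$D(x+y)\approx\mathbb E_zF(x,z)H(y,z),\qquad F,H\ge0 .$$

Kelley–Meka sifting shows that $D\le1+\varepsilon$ outside a very small set. The difficulty is the lower bound, since $A$ could lie in the small set where $D$ vanishes. The factors $F,H$ are products of many copies of $f$ and need not be spread.

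Section 2 shows that the upper bound on $D$ itself forces a strong lower-tail bound, provided that $F$ and $H$ are regular in an $L^1$ sense. Section 4 obtains this regularity by an entropy increment. These two sections contain the new ideas. Section 3 proves local versions of known tools, and Section 5 completes the proof.

Apart from standard facts on Bohr sets and classical inequalities, the proof is self-contained. Averages over finite sets are uniform unless stated otherwise, $L^p$ norms use probability measures, and $x_+=\max(x,0)$.

## 2. A lower-tail inequality for nonnegative matrix products

For $F:X\times Z\to\mathbb R$ and $A\subseteq X$, write $F_A(z)=\mathbb E[F(x,z)\mid x\in A]$.

**Theorem 3.** *For every $\theta\in(0,1)$ there are $\varepsilon\in(0,\theta]$ and an integer $C_0$ such that the following holds for all integers $d\ge1$. Let $X,Y,Z$ be finite probability spaces. Let $F$ on $X\times Z$, $H$ on $Y\times Z$, and $F_0,H_0$ on $Z$ take values in $[0,e^d]$. Put $D(x,y)=\mathbb E_zF(x,z)H(y,z)$. Suppose that*

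1. $\|D\|_{C_0d}\le1+\varepsilon$;
2. $|\mathbb E F_0H_0-1|\le\varepsilon$;
3. *for all $A\subseteq X$ and $A'\subseteq Y$ of measure at least $e^{-C_0d^2}$,*
$$\mathbb E_z|F_A-F_0|H_0\le\varepsilon,\qquad \mathbb E_zF_0|H_{A'}-H_0|\le\varepsilon .$$

*Then $\mathbb P(D<1-\theta)\le e^{-d}$.*

We first prove a tensorisation lemma. Let $\pi$ be a probability measure on a finite set $Z$, and write $\pi(\phi)=\int\phi\,d\pi$. Call $\Phi:Z^j\to[0,1]$ *$\lambda$-sparse* if, for every $I\subseteq[j]$ and all values of the variables outside $I$, the $\pi$-average of $\Phi$ over the variables in $I$ is at most $\lambda^{|I|}$.

**Lemma 4.** *Let $p\ge1$ and $\tau^{-1}\ge2$ be integers, and put $n=p\tau^{-2}$. Let $P$ be a random probability measure on $Z$. Given $P$, let $\mathbf z=(z_1,\dots,z_n)$ be independent samples from $P$. A* test *is a function $\phi:Z\to[-1,1]$ determined by $\mathbf z$.*

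*(a) Suppose that every test satisfies $|P(\phi)-\pi(\phi)|\le\tau^2$ with probability at least $1-\tau^{2p}$. Then, for $j\le p$ and $\Phi:Z^j\to[-1,1]$,*
$$\|(P-\pi)^{\otimes j}(\Phi)\|_2\le(8\tau)^j .$$

*(b) Suppose that every nonnegative test satisfies $P(\phi)\le8\pi(\phi)+\tau^2$ with probability at least $1-\tau^{2p}$. Then, for every $\tau^3$-sparse $\Phi:Z^p\to[0,1]$,*
$$\|P^{\otimes p}(\Phi)\|_2\le(6\tau)^p .$$

*Proof.* Split $\mathbf z$ into $p$ blocks of size $\tau^{-2}$, with empirical measures $P_1,\dots,P_p$. In case (a), put $K_i=P_i-\pi$ and call a function admissible if it is bounded by $1$ in absolute value. In case (b), put $K_i=P_i$ and call a function admissible if it is $\tau^3$-sparse.

Let $N_j$ be the supremum of $\|(K_1\otimes\dots\otimes K_j)(\Phi)\|_2$ over all *random* admissible functions $\Phi$ on $Z^j$ that are determined by blocks $j+1,\dots,p$. Then $N_0\le1$. By Jensen's inequality, conditioning on $P$, it suffices to prove the stated bounds for $N_j$.

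Fix such a $\Phi$, and put
$$\phi(z)=(K_1\otimes\dots\otimes K_{j-1})(\Phi(\cdot,z)).$$
This function is determined by the blocks other than block $j$, and we must bound $\|K_j(\phi)\|_2$.

For each fixed $z$, the function $\Phi(\cdot,z)$ is admissible. So is $\Phi(\cdot,z^*)$, where $z^*$ is the first sample in block $j$, and this function is determined by blocks $j,\dots,p$. Hence
$$\mathbb E\,\pi(\phi^2)\le N_{j-1}^2,\qquad \mathbb E\,P(\phi^2)=\mathbb E\,\phi(z^*)^2\le N_{j-1}^2. \tag{2.1}$$
Computing the variance conditionally on $P$ and the other blocks gives
$$\|P_j(\phi)-P(\phi)\|_2\le\tau N_{j-1}. \tag{2.2}$$

(a) Put $s=\pi(\phi^2)^{1/2}$ and $E=\{|\phi|>s/\tau\}$, so that $\pi(E)\le\tau^2$. Apply the hypothesis to the tests $1_E$ and $(\tau/s)\phi1_{E^c}$, reading the latter as $0$ if $s=0$. Outside an event of probability at most $2\tau^{2p}$, we have $P(E)\le2\tau^2$, and Cauchy–Schwarz on $E$ gives
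$$|(P-\pi)(\phi)|\le2\tau s+\sqrt2\,\tau P(\phi^2)^{1/2}.$$
The left side is always at most $2^j$. By (2.1) and (2.2),
$$N_j\le5\tau N_{j-1}+\sqrt2\cdot2^j\tau^p .$$
Induction gives $N_j\le(8\tau)^j$.

(b) Here $0\le\phi\le1$. The set $E=\{\phi>\tau^{-2}\pi(\phi)\}$ has $\pi(E)\le\tau^2$. Outside an event of probability at most $\tau^{2p}$, we have $P(E)\le9\tau^2$, and so
$$P(\phi)\le\tau^{-2}\pi(\phi)+3\tau P(\phi^2)^{1/2}.$$
The function $\tau^{-3}\int\Phi(\cdot,z)\,d\pi(z)$ is admissible, so $\|\pi(\phi)\|_2\le\tau^3N_{j-1}$. Therefore $N_j\le5\tau N_{j-1}+\tau^p$, and induction gives $N_j\le(6\tau)^j$. ∎

*Proof of Theorem 3.* Choose $\tau\le\theta/300$ with $\tau^{-1}$ an integer, and put
$$\tau_1=\tau^3/8,\quad\varepsilon=\tau_1^2/2,\quad p=2d,\quad n=p\tau^{-2},\quad K=e^{2d}/\varepsilon,\quad k=C_0d^2 .$$
We take $C_0$ large in terms of $\theta$. In particular, $e^k$ dominates every factor of the form $(2K)^{O_\theta(d)}$ below.

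**Step 1: normalisation.** Let $Z'=\{F_0H_0\ge\varepsilon\}$ and $\sigma=\mathbb E1_{Z'}F_0H_0\ge1-2\varepsilon$. Let $\pi$ be the probability measure on $Z'$ with density $F_0H_0/\sigma$. On $Z'$ define
$$a_x=\tfrac12\big(1+F(x,\cdot)/F_0\big),\qquad b_y=\tfrac12\big(1+H(y,\cdot)/H_0\big).$$
These functions take values in $[1/2,K]$.

Hypothesis 3 gives $\pi(|a_A-1|)\le\varepsilon$ whenever $A$ has measure at least $e^{-k}$. Hence, for every fixed $\phi:Z'\to[-1,1]$,
$$\mathbb P_x\big(|\pi(a_x\phi)-\pi(\phi)|>\varepsilon\big)\le2e^{-k}. \tag{2.3}$$
The same holds for $b_y$. In particular, $m(x)=\pi(a_x)$ and $m'(y)=\pi(b_y)$ each lie within $\varepsilon$ of $1$ outside a set of measure $2e^{-k}$. It follows that $\|m-1\|_{6n}$ and $\|m'-1\|_{6n}$ are at most $2\varepsilon$.

Put $Q(x,y)=\pi(a_xb_y)\ge1/4$ and $D'(x,y)=\pi((2a_x-1)(2b_y-1))$. Then $0\le D'\le D/\sigma$, and
$$Q-1=\tfrac14(D'-1)+\tfrac12(m-1)+\tfrac12(m'-1). \tag{2.4}$$
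Since $\|D'\|_{C_0d}\le1+4\varepsilon$,
$$\mathbb E\,(D')^{6n}1_{D'>1+5\varepsilon}\le(1+5\varepsilon)^{6n}\Big(\frac{1+4\varepsilon}{1+5\varepsilon}\Big)^{C_0d}\le\varepsilon^{6n}.$$
Thus $\|(D'-1)_+\|_{6n}\le6\varepsilon$. By (2.4), the function $E=4\varepsilon+(Q-1)_+$ satisfies
$$\|E\|_{6n}\le8\varepsilon\le\tau',\qquad\text{where }\tau'=\tau^2/8. \tag{2.5}$$

**Step 2: a sparse function.** Let $P_x$ be the probability measure with density $g_x=a_x/m(x)$ with respect to $\pi$. Both $g_x$ and $1$ are at most $2a_x$, so $|g_x-1|\le2a_x$. Define
$$\Phi(z_1,\dots,z_p)=\frac{\big|\mathbb E_x\prod_{i}(g_x(z_i)-1)\big|}{\mathbb E_x\prod_i2a_x(z_i)}\in[0,1].$$
We claim that $\Phi$ is $\tau^3$-sparse.

By symmetry, it suffices to fix $z_{j+1},\dots,z_p$ and average over the other variables. Put $W(x)=\prod_{i>j}2a_x(z_i)$. The denominator is at least $\mathbb EW$. Let $\Sigma(z_1,\dots,z_j)$ be the sign of the expectation in the numerator. The average of $\Phi$ is then at most
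$$\frac{\mathbb E_xW(x)\,|(P_x-\pi)^{\otimes j}(\Sigma)|}{\mathbb EW}. \tag{2.6}$$

We apply Lemma 4(a) with parameter $\tau_1$, drawing $x$ with density $W/\mathbb EW$. The joint law of $x$ and the $n_1=p\tau_1^{-2}$ samples has density at most $(2K)^{p+n_1}$ with respect to the product of the measure on $X$ and $\pi^{\otimes n_1}$. Under that product measure, any test $\phi$ is independent of $x$. Also
$$|P_x(\phi)-\pi(\phi)|\le|1-m(x)|+|\pi(a_x\phi)-\pi(\phi)|.$$
By (2.3), the left side therefore exceeds $2\varepsilon=\tau_1^2$ with probability at most $4e^{-k}(2K)^{p+n_1}\le\tau_1^{2p}$ under the joint law. Lemma 4(a) bounds (2.6) by $(8\tau_1)^j=\tau^{3j}$, proving the claim.

**Step 3: using the upper bound on $D$.** For a random $u=(x,y)\in X\times Y$, let $P_u$ have density $a_xb_y/Q(u)$ with respect to $\pi$. We verify the hypothesis of Lemma 4(b).

For a tuple $\mathbf z$ of length at most $6n$, put $W_{\mathbf z}(u)=\prod_ia_x(z_i)b_y(z_i)$. Under the probability density proportional to $W_{\mathbf z}$, the variables $x$ and $y$ are independent, and each has density at most $(2K)^{6n}$. Let $\bar a,\bar b$ be the resulting means of $a_x,b_y$. Applying (2.3) to the sign of $\bar a-1$ gives $\pi(|\bar a-1|)\le2\varepsilon$, and likewise for $\bar b$.

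Let $0\le\phi\le1$, and put $h(u)=\pi(a_xb_y\phi)$. Since $\bar a\bar b\ge1-|\bar a-1|-|\bar b-1|$, the weighted mean of $Q-h$ is
$$\pi\big(\bar a\bar b(1-\phi)\big)\ge1-\pi(\phi)-4\varepsilon .$$
Consequently
$$\mathbb E_uW_{\mathbf z}h\le\mathbb E_uW_{\mathbf z}(\pi(\phi)+E). \tag{2.7}$$

Now fix $\mathbf z$ of length $n$, and let $\phi$ be the value of a nonnegative test at $\mathbf z$. The function $W_{\mathbf z}h^{5n-1}$ is a nonnegative combination of weights $W_{\mathbf z'}$ with $\mathbf z'$ of length $6n-1$. We may therefore use it as the weight in (2.7). Hölder's inequality then gives
$$\mathbb E_uW_{\mathbf z}h^{5n}\le\mathbb E_uW_{\mathbf z}(\pi(\phi)+E)^{5n}.$$

Say that *failure* occurs if $P_u(\phi)>8\pi(\phi)+\tau^2$. Since $Q\ge1/4$, failure implies $h(u)>2(\pi(\phi)+\tau')$. With $E^*=\max(1,E/\tau')$, Markov's inequality gives
$$\mathbb E_uW_{\mathbf z}1_{\rm failure}\le2^{-5n}\,\mathbb E_uW_{\mathbf z}(E^*)^{5n}.$$
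Given $u$, the samples have density $W_{\mathbf z}/Q^n\le4^nW_{\mathbf z}$ with respect to $\pi^{\otimes n}$. Integrate over $\mathbf z$, and use $Q\le2E^*$ and (2.5):
$$\mathbb P(\text{failure})\le4^n2^{-5n}\,\mathbb E\,Q^n(E^*)^{5n}\le4^{-n}\,\mathbb E(E^*)^{6n}\le2\cdot4^{-n}\le\tau^{2p}.$$
Lemma 4(b) now yields $\|P_u^{\otimes p}(\Phi)\|_2\le(6\tau)^p$.

**Step 4: conclusion.** Put $\Delta(x,y)=\pi((g_x-1)b_y)=Q/m-m'$. Expanding the $p$-th power and using the definition of $\Phi$,
$$\mathbb E\Delta^p=\int\Big(\mathbb E_x\prod_i(g_x(z_i)-1)\Big)\Big(\mathbb E_y\prod_ib_y(z_i)\Big)d\pi^{\otimes p}\le2^p\,\mathbb E_u\,Q^pP_u^{\otimes p}(\Phi).$$
By (2.5), $\|Q\|_{2p}\le2$. Cauchy–Schwarz therefore gives $\mathbb E\Delta^p\le(24\tau)^p$.

Recall that $p$ is even. Outside a set of measure at most $3^{-p}+4e^{-k}\le e^{-d}$, we thus have $|\Delta|\le72\tau$ and $|m-1|,|m'-1|\le\varepsilon$. At such points $Q\ge1-2\varepsilon-72\tau$, and (2.4) gives
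$$D\ge\sigma D'\ge1-14\varepsilon-288\tau\ge1-\theta. \qquad∎$$

## 3. Bohr sets, almost-periodicity and sifting

Let $G=\mathbb Z/M\mathbb Z$ with $M$ prime. For $S\subseteq G$, write $\mu_S$ for the uniform probability measure, $kS$ for the $k$-fold sumset, and $c\cdot S$ for the dilate. For a signed measure $\lambda$, put $\|\lambda\|=\sum_x|\lambda(x)|$.

Put $e_\gamma(x)=e^{2\pi i\gamma x/M}$. For $\Theta=\sum_\gamma\widehat\Theta(\gamma)e_\gamma$, write $\|\widehat\Theta\|_1=\sum_\gamma|\widehat\Theta(\gamma)|$. By Parseval and Cauchy–Schwarz,
$$\Theta(x)=\sum_s\phi(s)\phi'(s+x)\quad\Longrightarrow\quad\|\widehat\Theta\|_1\le\Big(\sum|\phi|^2\sum|\phi'|^2\Big)^{1/2}. \tag{3.1}$$

The Bohr set with frequency set $\Gamma\subseteq G$, rank $R=|\Gamma|\ge1$ and radius $\rho$ is
$$B=B(\Gamma,\rho)=\{x:\|\gamma x/M\|_{\mathbb R/\mathbb Z}\le\rho\text{ for all }\gamma\in\Gamma\}.$$
Put $B_\delta=B(\Gamma,\delta\rho)$. The set $B$ is *regular* if $\big||B_{1+\delta}|/|B|-1\big|\le100R|\delta|$ whenever $|\delta|\le1/(100R)$.

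We use two standard facts, for $\rho\le1$ (see [TV, §4.4]): $|B|\ge\rho^RM$, and $B_\delta$ is regular for some $\delta\in[1/2,1]$. If $B$ is regular and $\delta\le1/(100R)$, then
$$\|\mu_{x+B}-\mu_B\|\le200R\delta\qquad(x\in B_\delta). \tag{3.2}$$
Dilation by a nonzero element of $G$ preserves rank, radius and regularity.

### Almost-periodicity

The next lemma is a form of Croot–Sisask almost-periodicity [CS], bootstrapped as in Sanders [S2]. The martingale argument and the use of Bernstein's inequality are due to Fei [F]; we adapt them to Bohr sets. The Riesz product argument follows Sanders's local version [S1] of Chang's lemma.

**Lemma 5.** *Let $0<\varepsilon,\kappa\le1$, and let $k,q,\ell$ be positive integers. Let $B$ be a regular Bohr set of rank $R$ and radius $\rho\le1$, and let $A\ne\emptyset$ satisfy $|A+B|\le e^k|A|$. There are a random element $\xi$ of $2\ell B$ and a regular Bohr set $B^*\subseteq B$, of rank at most $R+J$ and radius $\gg\kappa\rho/(R^2J)$, where $J=O(\varepsilon^{-2}kq\ell)$, with the following properties.*

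*(a) If $Y\neq\emptyset$, $|Y+2\ell B|\le2|Y|$, $h:G\to[-1,1]$ and $g(y)=\mathbb E_{a\in A}h(y+a)$, then*
$$\mathbb P_{y\in Y,\,\xi}\big(|g(y+\xi)-g(y)|>\varepsilon\big)\le e^{-q}.$$

*(b) For all $\Theta:G\to\mathbb R$ and $x\in B^*$,*
$$|\mathbb E\Theta(\xi+x)-\mathbb E\Theta(\xi)|\le\kappa\|\Theta\|_\infty+3\cdot2^{-\ell}\|\widehat\Theta\|_1 .$$

*Proof.* Put $m=\lceil8\ell(q+2)\varepsilon^{-2}\rceil$ and $J=16(km+2)$. Choose $(\mathbf a,b)\in A^m\times B$ uniformly. Then choose $(\mathbf a',b')\in A^m\times B$ uniformly subject to
$$\mathbf a'+b'\mathbf 1=\mathbf a+b\mathbf 1 .$$
The second pair is also uniformly distributed. Given the common vector, $b$ and $b'$ are independent and uniform on a set $T\subseteq B$. That vector lies in $(A+B)^m$ and occurs with probability $|T|/(|A|^m|B|)$. Hence
$$\mathbb E\,|B|/|T|\le e^{km}. \tag{3.3}$$
Take $\ell$ independent copies of this construction, and put $\xi=\sum_{i\le\ell}(b_i'-b_i)$.

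(a) Define a path by $y_i=y_{i-1}+b_i'-b_i$. Then $y_{i-1}+a_{i,s}=y_i+a'_{i,s}$ for all $s\in[m]$. Therefore $g(y_\ell)-g(y_0)=S(y_0)-S'(y_\ell)$, where
$$S(y_0)=\sum_i\big(\mathbb E_{s\in[m]}h(y_{i-1}+a_{i,s})-g(y_{i-1})\big),\qquad S'(y_\ell)=\sum_i\big(\mathbb E_{s\in[m]}h(y_i+a'_{i,s})-g(y_i)\big).$$
In $S$ the path is determined from its starting point, and in $S'$ from its endpoint.

Fix the starting point. Given the earlier copies, the $i$-th summand of $S$ is a centred average of $m$ independent variables with values in $[-1,1]$. By Hoeffding's lemma, its conditional moment generating function at $\lambda$ is at most $e^{\lambda^2/2m}$. So, for each fixed $y$,
$$\mathbb P(|S(y)|>\varepsilon/2)\le2e^{-\varepsilon^2m/8\ell}\le2e^{-q-2}.$$
Exposing the copies in reverse order gives the same bound for $S'(y)$, for each fixed $y$. Since $y\mapsto y+\xi$ injects $Y$ into $Y+2\ell B$, the probability in (a) is at most $6e^{-q-2}\le e^{-q}$.

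(b) We have $\mathbb Ee_\gamma(\xi)=\omega(\gamma)^\ell$, where $\omega(\gamma)=\mathbb E|\mathbb E_{x\in T}e_\gamma(x)|^2$. Let $\Delta=\{\gamma:\omega(\gamma)\ge1/2\}$.

Choose a regular $B'=B_\delta$ with $1/(200RJ)\le\delta\le1/(100RJ)$. The measure $\beta=\mu_{B+JB'}*\mu_{B'}^{*J}$ satisfies $\beta\ge\mu_B/2$. Put $\Xi=\{\gamma:|\mathbb E_{B'}e_\gamma|\ge1/3\}$. Call $\Lambda\subseteq\Delta$ *independent* if no nontrivial $\{0,\pm1\}$-combination of its elements lies in $\Xi$.

Suppose that $\Lambda$ is independent and $|\Lambda|=J$. Given $T$, choose unimodular $c_\gamma$ with $c_\gamma\mathbb E_{x\in T}e_\gamma(x)\ge0$, and put
$$\Pi=\prod_{\gamma\in\Lambda}\big(1+\tfrac14\operatorname{Re}(c_\gamma e_\gamma)\big).$$
Expanding the product gives $\int\Pi\,d\beta\le1+3^J3^{-J}=2$. Hence $\mathbb E_{x\in T}\Pi(x)\le4|B|/|T|$. Jensen's inequality and the bound $\log(1+s)\ge s-s^2$ for $|s|\le1/4$ give
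$$\sum_{\gamma\in\Lambda}\Big(\tfrac14|\mathbb E_{x\in T}e_\gamma(x)|-\tfrac1{16}\Big)\le\log\frac{4|B|}{|T|}.$$
Averaging over $T$ and using (3.3), we obtain $J/16\le km+\log4$, a contradiction.

So a maximal independent set $\Lambda$ has fewer than $J$ elements. Every $\gamma\in\Delta$ is the sum of some $\gamma'\in\Xi$ and a $\{0,\pm1\}$-combination of $\Lambda$. Moreover $|1-e_{\gamma'}(x)|\le3\|\mu_{x+B'}-\mu_{B'}\|$.

Let $B^*$ be a regular Bohr set with frequency set $\Gamma\cup\Lambda$, where $\Gamma$ is that of $B$, and with radius a sufficiently small constant multiple of $\kappa\rho/(R^2J)$. By (3.2), for $x\in B^*$ and $\gamma\in\Delta$ we have $e_\gamma(x)=e^{i\vartheta_\gamma}$ with $|\vartheta_\gamma|\le\kappa/2$.

Fix such an $x$. Put $\eta=2^{-\ell}\|\widehat\Theta\|_1$ and
$$P(s)=\sum_{\gamma\in\Delta}\widehat\Theta(\gamma)\omega(\gamma)^\ell e^{i\vartheta_\gamma s}\qquad(s\in\mathbb R).$$
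For integers $s$ we have $|P(s)-\mathbb E\Theta(\xi+sx)|\le\eta$. Bernstein's inequality states that $\sup_{\mathbb R}|P'|\le(\kappa/2)\sup_{\mathbb R}|P|$. It implies first that $\sup_{\mathbb R}|P|\le2\sup_{\mathbb Z}|P|$, and then that $|P(1)-P(0)|\le\kappa(\|\Theta\|_\infty+\eta)$. This proves (b). ∎

### Conventions

From now on, $L$ is an integer that is large in terms of all fixed parameters. Implied constants may depend on those parameters. The notation $o(1)$ refers to $L\to\infty$, uniformly in all other data.

A Bohr set has *level $j$* if it is regular, its rank is at most $jL^5$, and its radius lies in $[L^{-jL},1]$. A set of level $j$ also has every higher level. In the statements below we assume $j\le L^2/2$, so that all ranks that occur are at most $L^7$.

A function $f:G\to[0,e^L]$ is *$j$-spread* if $\mathbb E_{u+B}f\le1$ for all $u\in G$ and all $B$ of level $j$. If $f$ is $j$-spread, so is $x\mapsto f(u+cx)$ for any $u$ and any $c\ne0$.

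For each regular $B$, fix a regular set $B^\flat=B_\delta$ with $L^{-12}/2\le\delta\le L^{-12}$. By regularity,
$$L^2B^\flat\subseteq B,\qquad|B+L^2B^\flat|\le2|B|,\qquad\|\mu_{x+B}-\mu_B\|\le L^{-2}\quad(x\in L^2B^\flat). \tag{3.4}$$
In particular, for nonempty symmetric $S\subseteq L^2B^\flat$,
$$\mu_B\le2\,\mu_{B+S}*\mu_S. \tag{3.5}$$

### Sifting

The following is the sifting argument of Kelley and Meka [KM], in an asymmetric form (compare [FHHK, Bk]), with the bootstrapping of Bloom and Sisask [BS].

**Lemma 6.** *Fix $\varepsilon\in(0,1]$ and an integer $K\ge1$. There is a constant $C_1$ with the following property. Let $B$ have level $j$, let $f$ be $(j+C_1)$-spread, and let $F:B\to[0,e^{KL}]$ have mean $1$. Then $g(y)=\mathbb E_{s\in B}F(s)f(s+y)$ satisfies*
$$\|g\|_{L^{KL}(B^\flat)}\le1+\varepsilon .$$

*Proof.* Suppose not. Put $n=KL$, $B'=B^\flat$, $B''=(B')^\flat$ and $Y=B'+B''$. Extend $F$ by zero, and replace $f$ by $f1_{B+B'}$. This preserves spreadness and the values of $g$ on $B'$. Now $\|g\|_\infty\le e^L$, and (3.1) gives $\|\widehat g\|_1\le2e^{(K+1)L}$.

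By (3.5),
$$\mathbb E_{x\in B'',y\in Y}\,g(x+y)^n\ge\tfrac12(1+\varepsilon)^n .$$
Put $S=\{g\ge1+\varepsilon/2\}$ and $\varepsilon'=\varepsilon/100$. Since $L$ is large,
$$\mathbb E_{x\in B'',y\in Y}\,g(x+y)^n\big(1-1_{S^c}(x+y)/\varepsilon'\big)\ge1. \tag{3.6}$$

For $x\in B''$ we have $g(x+y)=|B|^{-1}\sum_{s\in B+B''}F(s-x)f(s+y)$. Choose $s_1,\dots,s_n\in B+B''$ and $\lambda,\lambda'\in[0,1]$ independently and uniformly. Set
$$A=\Big\{x\in B'':\prod_ie^{-KL}F(s_i-x)\ge\lambda\Big\},\qquad A'=\Big\{y\in Y:\prod_ie^{-L}f(s_i+y)\ge\lambda'\Big\}.$$
Then $g(x+y)^n=\Omega\,\mathbb E1_A(x)1_{A'}(y)$ on $B''\times Y$, where $\Omega\le(2e^{(K+1)L})^n=e^{O(L^2)}$. By (3.6), there is a choice of $A,A'$, each of relative density at least $1/\Omega$, with
$$\mathbb P_{x\in A,y\in A'}(x+y\notin S)\le\varepsilon'.$$

Apply Lemma 5 to $A$ and $(B'')^\flat$, with accuracy $\varepsilon'$ and $\kappa=\varepsilon'e^{-L}$. Choose $k,q=O(L^2)$ and $\ell=O(L)$ such that
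$$e^k\ge2\Omega,\qquad\Omega e^{-q}\le\varepsilon',\qquad3\cdot2^{-\ell}\|\widehat g\|_1\le\varepsilon'.$$
The sumset conditions on $A$ and $Y$ follow from (3.4). The rank increases by $O(L^5)$ and the radius is multiplied by at least $e^{-O(L)}$. Thus $B^*$ has level $j+C_1$ for a suitable constant $C_1$.

Part (a), with $h=1_S$, gives $\mathbb P_{x\in A,y\in A',\xi}(x+y+\xi\notin S)\le3\varepsilon'$. Hence $\Theta(s)=\mathbb E_{x\in A,y\in A'}g(x+y+s)$ satisfies $\mathbb E\Theta(\xi)\ge1+\varepsilon/4$. Part (b) then gives
$$\mathbb E_{s\in B^*}\mathbb E\,\Theta(\xi+s)\ge1+\varepsilon/4-2\varepsilon'>1 .$$
The left side is a convex combination of averages $\mathbb E_{u+B^*}f$. This contradicts spreadness. ∎

## 4. Spread functions do not concentrate on the lower tail

**Proposition 7.** *Fix $t\ge2$ and $\theta\in(0,1)$. There are $\varepsilon=\varepsilon(\theta)\in(0,1/2)$ and integers $K,C_2$ with the following property. Let $B_\circ$ have level $j$, let $f$ be $(j+C_2)$-spread, and let $D:G\to[0,\infty)$. Suppose that:*

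*(i) $\|D\|_{L^{KL}(u+B)}\le1+\varepsilon$ for all $u\in G$ and all $B\subseteq B_\circ$ of level $j+C_2$;*

*(ii) there are a finite probability space $Z$ and functions $F,H:G\times Z\to[0,e^{tL}]$ such that*
$$|D(x+y)-\mathbb E_zF(x,z)H(y,z)|\le\varepsilon\qquad(x,y\in2B_\circ).$$

*Then $h=f\cdot(1-D)_+-\varepsilon^{-1}(1-D)_+$ satisfies $\mathbb E_{x,y\in B_\circ}h(x+y)\le\theta$.*

*Proof.* Let $\varepsilon_0,C_0$ be given by Theorem 3 for $\theta_0=\theta/10$. Put $\varepsilon=\varepsilon_0/2$, $d=tL$ and $K=C_0t$. We choose $C_2$ at the end, so that every Bohr set in the proof has level $j+C_2$. No implied constant depends on $C_2$.

For a measure $\lambda$, write $F_\lambda(z)=\sum_x\lambda(x)F(x,z)$, and similarly for $H$. Suppose that $B$ is as in (i) and $b+B\subseteq2B_\circ$. By (i) and (ii),
$$\mathbb E_zF(x,z)H_{b+B}(z)\le2\qquad(x\in2B_\circ). \tag{4.1}$$
Hence, for measures $\lambda,\lambda'$ on $2B_\circ$,
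$$\mathbb E_z|F_\lambda-F_{\lambda'}|H_{b+B}\le2\|\lambda-\lambda'\|. \tag{4.2}$$
Both estimates also hold with $F$ and $H$ interchanged. Furthermore, $\mathbb E_{u+B}|h|\le1+\varepsilon^{-1}$ for all $u$.

A *cell* is a triple $\mathcal C=(a,b,B)$, where $B\subseteq B_\circ$ is a regular Bohr set and both $a+2B$ and $b+2B$ lie in $2B_\circ$. With $\eta(x)=(1+x)\log(1+x)$, define
$$h(\mathcal C)=\mathbb E_{x,y\in B}h(a+b+x+y),\qquad\operatorname{Ent}(\mathcal C)=\mathbb E_z\,\eta(F_{a+B}H_{b+B}).$$
Spreadness gives $h(\mathcal C)\le1$, and (4.1) gives $0\le\operatorname{Ent}(\mathcal C)\le9d$.

**Claim.** *If $h(\mathcal C)\ge\theta/2$, then there is a random cell $\mathcal C'$ with*
$$\mathbb Eh(\mathcal C')=h(\mathcal C)+O(L^{-2}),\qquad\mathbb E\operatorname{Ent}(\mathcal C')\ge\operatorname{Ent}(\mathcal C)+\delta,$$
*where $\delta=(\theta_0\varepsilon_0)^2/50$. In passing to $\mathcal C'$, the rank increases by $O(L^4)$ and the radius is multiplied by at least $L^{-O(1)}$.*

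We first deduce the proposition from the claim. Suppose that $\mathcal C_0=(0,0,B_\circ)$ has $h(\mathcal C_0)>\theta$, and put
$$\Psi(\mathcal C)=\operatorname{Ent}(\mathcal C)+(18d/\theta)\,h(\mathcal C).$$
Then $\Psi(\mathcal C_0)>18d$. Any cell with $\Psi>18d$ has $h(\mathcal C)\ge\theta/2$, so the claim supplies a cell on which $\Psi$ is larger by at least $\delta-O(1/L)\ge\delta/2$. Since $\Psi=O(L)$, we reach a contradiction after $O(L)$ steps. These steps add $O(L^5)$ to the rank and multiply the radius by at least $L^{-O(L)}$. They therefore stay within level $j+C_2$ for a suitable constant $C_2$.

It remains to prove the claim. Translating $F,H,D,f$, we may assume that $a=b=0$, with (ii) valid on $2B$. Put
$$B'=B^\flat,\qquad B''=(B')^\flat,\qquad F_0=F_B,\qquad H_0=H_B .$$
Call $s\in B$ *$F$-irregular* if some $A\subseteq B''$ with $|A|\ge e^{-C_0d^2}|B''|$ satisfies
$$\mathbb E_z\mathbb E_{\zeta\in B'}|F_{s+\zeta+A}-F_0|H_0>\varepsilon_0. \tag{4.3}$$
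Define $H$-irregularity symmetrically.

**Step 1: there are many irregular points.** Suppose that each kind of irregular point has density at most $\theta_0$ in $B$.

Since $h(\mathcal C)>0$ and $f$ is spread, we have $\mathbb E_{x,y\in B}(1-D)_+(x+y)\le\varepsilon$. Together with (i) and (ii), this gives $|\mathbb EF_0H_0-1|\le2\varepsilon=\varepsilon_0$.

Suppose that $s$ is not $F$-irregular and $s'$ is not $H$-irregular. Apply Theorem 3 with $X=Y=B''$, with the space $Z\times B'$ of pairs $(z,\zeta)$, and with the functions
$$F(s+\zeta+x,z),\qquad H(s'-\zeta+y,z),\qquad F_0(z),\qquad H_0(z).$$
The resulting matrix product is within $\varepsilon$ of $D(s+s'+x+y)$, so all three hypotheses hold. Thus $D(s+s'+x+y)\ge1-\theta_0-\varepsilon$ for all but a proportion $e^{-d}$ of the pairs $(x,y)$. It follows that
$$\mathbb E_{x,y\in B''}\big[f\cdot(1-D)_+\big](s+s'+x+y)\le\theta_0+\varepsilon+e^{L-d}\le2\theta_0 .$$

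For all other pairs $(s,s')$, this average is at most $1$. Now average over $s,s'\in B$. The average over $s'$ is a function of $s+x+y$ bounded by $1$, so (3.4) lets us remove the shift $x+y$. We obtain $h(\mathcal C)\le4\theta_0+L^{-2}<\theta/2$, a contradiction.

By symmetry, we may therefore assume that the $F$-irregular points have density greater than $\theta_0$.

**Step 2: replacing $A$ by a Bohr set.** Let $s$ and $A$ satisfy (4.3). Put
$$W_z(\zeta)=(F(s+\zeta,z)-F_0(z))H_0(z).$$
Then $|W_z|\le e^{2d}$, and (4.1) gives $\mathbb E_z|W_z(\zeta)|\le4$ for $\zeta\in B$. Let $\sigma_z(\zeta)$ be the sign of $F_{s+\zeta+A}(z)-F_0(z)$ for $\zeta\in B'$, and zero elsewhere. Put
$$g_z(\zeta)=\mathbb E_{a\in A}\sigma_z(\zeta-a),\qquad\Theta(x)=\mathbb E_z\mathbb E_{\zeta\in B'}W_z(\zeta)g_z(\zeta+x).$$
Shifting $\zeta$ in (4.3) and using (3.4) gives $\Theta(0)\ge\varepsilon_0-4L^{-2}$. Also $\|\Theta\|_\infty\le4$, and (3.1) gives $\|\widehat\Theta\|_1\le e^{2d}$.

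Apply Lemma 5 to $-A$ and $(B'')^\flat$, with $k=O(L^2)$, $q=3d$, $\ell=4d$, and with both the accuracy and $\kappa$ equal to $\varepsilon_0/20$. The resulting set $B^*(s)\subseteq B''$ has the rank and radius required by the claim. Using part (a) for each $z$ with $Y=B'$, and then part (b), we obtain
$$\mathbb E\Theta(\xi+x)\ge\Theta(0)-\tfrac25\varepsilon_0-o(1)\qquad(x\in B^*(s)).$$
Average over $x\in B^*(s)$, shift $\zeta$ by $-x$, and use $|g_z|\le1$. This gives
$$\mathbb E_z\mathbb E_{\zeta\in B'}|F_{s+\zeta+B^*(s)}-F_0|H_0\ge\varepsilon_0/2. \tag{4.4}$$
If $s$ is not $F$-irregular, put $B^*(s)=B''$.

**Step 3: the entropy increment.** Choose $s,s'\in B$ and $\zeta,\zeta'\in B'$ independently and uniformly, and set
$$\mathcal C'=(s+\zeta,\ s'+\zeta',\ B^*(s)).$$
This is a cell, by (3.4).

We have $\mathbb Eh(\mathcal C')=\mathbb Eh(s+s'+\zeta+\zeta'+x+y)$, where $x,y$ are uniform on $B^*(s)$. Averaging over $\zeta'$ produces a bounded function, so (3.4) lets us absorb $\zeta+x+y$ into $s'$. Then, averaging over $s$ instead, we absorb $\zeta'$ into $s'$. Hence $\mathbb Eh(\mathcal C')=h(\mathcal C)+O(L^{-2})$.

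Put
$$U=F_{s+\zeta+B^*(s)}H_{s'+\zeta'+B^*(s)},\qquad U_1=F_{s+\zeta+B^*(s)}H_0,\qquad U_0=F_0H_0 .$$
For fixed $s$, the law of $s'+\zeta'+y$ is within $L^{-2}$ of $\mu_B$. The law of $s+\zeta+x$ is within $2L^{-2}$ of $\mu_B$: first absorb $x$ into $\zeta$, and then $\zeta$ into $s$. By (4.2) and its symmetric form,
$$\mathbb E\big|\mathbb E[U\mid z,s,\zeta]-U_1\big|=O(L^{-2}),\qquad\mathbb E\big|\mathbb E[U\mid z]-U_0\big|=O(L^{-2}). \tag{4.5}$$
The first estimate and (4.4) give $\mathbb E|U-U_0|\ge\theta_0\varepsilon_0/2-O(L^{-2})$.

Since $\eta''(x)=1/(1+x)$, Taylor's theorem gives
$$\eta(U)-\eta(U_0)\ge\eta'(U_0)(U-U_0)+\frac{(U-U_0)^2}{2(1+U+U_0)} .$$
The factor $\eta'(U_0)$ depends only on $z$ and is $O(L)$. By (4.5), the first term on the right has expectation $O(1/L)$. Since $\mathbb EU,\mathbb EU_0\le2$, Cauchy–Schwarz shows that the second has expectation at least $(\mathbb E|U-U_0|)^2/10$. The expected entropy gain is therefore at least $(\theta_0\varepsilon_0)^2/40-o(1)\ge\delta$. ∎

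## 5. Counting solutions

Fix $V$ as in Theorem 1, and let $\mathcal S=\ker V\cap\mathbb Z^t$. We use the complexity hypothesis in the following form. There is an integer $c\ge1$ such that, for each $i\in[t]$, there are $v,w\in\mathcal S$ with
$$v_i=w_i=c,\qquad v_lw_l=0\quad(l\ne i). \tag{5.1}$$
Indeed, for each of the two classes there is a rational point at which the forms of that class vanish and $\psi_i=1$. We then clear denominators. Fix one such pair for each $i$.

Fix also a basis $b^{(1)},\dots,b^{(t-r)}$ of $\mathcal S$. Since $\mathbb Z^t/\mathcal S$ is torsion-free, these vectors remain linearly independent modulo every prime. We assume that $M>c$.

Given a regular Bohr set $B^{(0)}$, choose regular sets
$$B^{(1)}=B^{(0)}_\delta,\qquad B^{(2)}=B^{(1)}_{\delta'},\qquad\text{with }\delta,\delta'\in[e^{-2tL}/2,\,e^{-2tL}].$$
Each of these steps increases the level by at most one. Let
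$$\omega=\sum_\nu x_\nu b^{(\nu)}\in G^t,$$
where the $x_\nu$ are independent and uniform on $B^{(1)}$.

Let $f:G\to[0,e^L]$ and $i\in[t]$. For $u\in G$, put $\mathbf y(u)=\omega+(u-\omega_i)\mathbf 1$. This is a random solution modulo $M$ whose $i$-th coordinate is $u$. For $I\subseteq[t]\setminus\{i\}$, define the dual function
$$D_{i,I}(u)=\mathbb E\prod_{l\in I}f(y_l(u)).$$

Let $(v,w)$ be any of the fixed pairs, and let $s,s'\in B^{(2)}$. By (3.2), adding $sv+s'w$ to $\omega$ changes its law by $O(L^7e^{-2tL})$ in total variation. The product above is at most $e^{tL}$. Hence
$$D_{i,I}(u+sv_i+s'w_i)=\mathbb E\prod_{l\in I}f\big(y_l(u)+sv_l+s'w_l\big)+o(1). \tag{5.2}$$

**Lemma 8.** *Fix $\varepsilon>0$ and $K\ge1$. There is a constant $C_3$ such that, if $B\subseteq B^{(2)}$ has level $j$ and $f$ is $(j+C_3)$-spread, then*
$$\|\max(1,D_{i,I})\|_{L^{KL}(u+B)}\le1+\varepsilon\qquad\text{for all }i,I,u .$$

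*Proof.* Write $\widetilde D_I=\max(1,D_{i,I})$, so that $\widetilde D_\emptyset=1$. Choose $\varepsilon'\in(0,1]$ and an integer $K'\ge3tK$ with
$$e^{t/K'}(1+\varepsilon')<(1+\varepsilon)^{1/t},$$
and put $n=K'L$. By Hölder's inequality, it suffices to show that, for $l\in I$, the ratio $\mathcal R=\widetilde D_I/\widetilde D_{I\setminus\{l\}}$ has $L^n(u+B)$ norm at most $(1+\varepsilon)^{1/t}$.

Take the pair $v,w$ belonging to the index $l$. Interchanging them if necessary, assume that $v_i=0$. Fix $u'\in G$, and let $\mathbf y=\mathbf y(u')$. By (5.1), the product in (5.2) over the indices in $I\setminus\{l\}$ factors as $F_{\mathbf y}(s)H_{\mathbf y}(s')$. Put
$$\bar F_{\mathbf y}=\mathbb E_{s\in B}F_{\mathbf y}(s),\qquad W_{\mathbf y}(s')=\bar F_{\mathbf y}H_{\mathbf y}(s')\le e^{tL}.$$
If $\bar F_{\mathbf y}\ge e^{-2tL}$, put
$$g_{\mathbf y}(s')=\bar F_{\mathbf y}^{-1}\,\mathbb E_{s\in B}F_{\mathbf y}(s)f(y_l+cs+cs').$$
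Otherwise put $g_{\mathbf y}=0$. For suitable $C_3$, Lemma 6 gives $\|g_{\mathbf y}\|_{L^n(B^\flat)}\le1+\varepsilon'$.

Averaging (5.2) over $s\in B$ gives, for $s'\in B^\flat$,
$$D_{i,I\setminus\{l\}}(u'+s'w_i)=\mathbb E_{\mathbf y}W_{\mathbf y}(s')+o(1),\qquad D_{i,I}(u'+s'w_i)=\mathbb E_{\mathbf y}W_{\mathbf y}(s')g_{\mathbf y}(s')+o(1).$$
By Hölder's inequality, $\mathbb EWg\le(\mathbb EW)^{1-1/n}e^{tL/n}(\mathbb Eg^n)^{1/n}$. Therefore
$$\mathcal R(u'+s'w_i)\le(1+o(1))\,e^{t/K'}\max\big(1,\mathbb E_{\mathbf y}g_{\mathbf y}(s')^n\big)^{1/n}.$$
Take $n$-th powers and average over $s'\in B^\flat$. The resulting bound holds for every $u'$, so (3.5) with $S=w_i\cdot B^\flat$ gives
$$\|\mathcal R\|_{L^n(u+B)}\le4^{1/n}(1+o(1))\,e^{t/K'}(1+\varepsilon')\le(1+\varepsilon)^{1/t}. \qquad∎$$

### Proof of Theorem 1

**Constants.** Put $\delta_t=1/2$. For $i=t,\dots,1$, define
$$\theta_i=\delta_i/5,\qquad\varepsilon_i=\varepsilon(\theta_i),\qquad\delta_{i-1}=\varepsilon_i\theta_i,$$
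where $\varepsilon(\cdot)$ comes from Proposition 7. Let $K,C_2$ be the largest of the constants that the proposition gives for $\theta_1,\dots,\theta_t$. Let $C_3$ be given by Lemma 8 for $\delta_0$ and $K$, and put $C_4=3+C_2+C_3$. All these constants depend only on $V$.

**Choosing a spread function.** Let $C_V$ be an integer exceeding both $c$ and the sum of the absolute values of the entries of $V$. Choose a prime $M$ with $C_VN<M\le2C_VN$, and regard $A$ as a subset of $G$. Every solution modulo $M$ in $A^t$ is then an integer solution. Choose an integer $L=O(\mathcal L)$, large in terms of $V$, with $|A|\ge e^{-L}M$.

Let $\alpha_j$ be the largest density of $A$ on a translate of a Bohr set of level $j$. The group $G=B(\{0\},1)$ has level $1$, so
$$e^{-L}\le\alpha_1\le\alpha_2\le\dots\le1 .$$
Hence some $j=O(L)$ satisfies $\alpha_j\ge(1-\delta_0)\alpha_{j+C_4}$. The function $f=1_A/\alpha_{j+C_4}$ is $(j+C_4)$-spread. Moreover, there are $u_0\in G$ and $B^{(0)}$ of level $j$ such that
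$$\mathbb E_uf(u)\ge1-\delta_0,$$
where from now on $u$ is uniform on $u_0+B^{(0)}$.

Construct $B^{(1)},B^{(2)}$ and $\omega$ as above. By (3.2), shifting $u$ by a sum of $O(1)$ elements of $B^{(1)}$ changes the average of any function bounded by $O(e^{tL})$ by $o(1)$. We use this freely.

**Adding one coordinate at a time.** Put
$$T_i=\mathbb E_{u,\omega}\prod_{l\le i}f(u+\omega_l).$$
We prove by induction that $T_i\ge1-\delta_i$. This holds for $i=0$, since $T_0=1$.

Let $i\ge1$ and $D=D_{i,[i-1]}$. Shifting $u$ by $-\omega_i$ gives
$$T_{i-1}=\mathbb E_uD(u)+o(1),\qquad T_i=\mathbb E_uf(u)D(u)+o(1).$$
Lemma 8 with $B=B^{(2)}$, averaged over $u$, gives $\mathbb E_u\max(1,D)\le1+\delta_0+o(1)$. By the induction hypothesis,
$$\mathbb E_u(1-D)_+=\mathbb E_u\max(1,D)-\mathbb E_uD\le2\delta_{i-1}+o(1). \tag{5.3}$$

Let $B_\circ=c\cdot(B^{(2)})^\flat$. This set lies in $B^{(2)}$ and has level $j+3$. For each $u$, apply Proposition 7 with parameter $\theta_i$ to $f(u+\cdot)$ and $D(u+\cdot)$. Hypothesis (i) follows from Lemma 8. For hypothesis (ii), take the pair $v,w$ belonging to $i$, let $Z$ carry the law of $\mathbf y=\mathbf y(u)$, and put
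$$F(x,\mathbf y)=\prod_{l<i,\ w_l=0}f(y_l+c^{-1}xv_l),\qquad H(x,\mathbf y)=\prod_{l<i,\ w_l\ne0}f(y_l+c^{-1}xw_l).$$
Since $c^{-1}\cdot(2B_\circ)\subseteq B^{(2)}$, hypothesis (ii) follows from (5.1) and (5.2).

Average the conclusion of the proposition over $u$, and use (5.3):
$$\mathbb E_u\,f\cdot(1-D)_+\le\theta_i+\varepsilon_i^{-1}\mathbb E_u(1-D)_++o(1)\le3\theta_i+o(1).$$
Therefore
$$T_i\ge\mathbb E_uf-\mathbb E_u\,f\cdot(1-D)_+-o(1)\ge1-\delta_0-3\theta_i-o(1)\ge1-\delta_i .$$
This completes the induction.

**Conclusion.** We have $T_t\ge1/2$ and $f\le e^L1_A$. So the random solution $u\mathbf 1+\omega$ lies in $A^t$ with probability at least $e^{-tL}/2$. It takes any given value with probability at most $|B^{(1)}|^{-(t-r)}$.

The set $B^{(1)}$ has level $O(L)$, so its rank is $O(L^6)$ and its radius is at least $L^{-O(L^2)}$. Thus $|B^{(1)}|\ge\exp(-O(L^8\log L))M$. The number of solutions in $A^t$ is therefore at least
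$$\tfrac12e^{-tL}|B^{(1)}|^{t-r}\ge\exp(-O(\mathcal L^8\log\mathcal L))\,N^{t-r}. \qquad∎$$

### Proof of Corollary 2

By (5.1), for $i\ne l$ the form $y_i-y_l$ does not vanish identically on $\ker V$. Hence $[N]^t$ contains only $O(N^{t-r-1})$ solutions with a repeated coordinate.

Suppose that a nonempty set $A\subseteq[N]$ has no nontrivial solution. Theorem 1 gives $\log N\ll\mathcal L^8\log\mathcal L$. Since $\mathcal L\le2+\log N$, it follows that
$$|A|/N\ll\exp\big(-c'(\log N/\log\log N)^{1/8}\big)$$
for some $c'=c'(V)>0$. If $A$ consists of primes, Chebyshev's estimate shows that its relative density in the primes is $O(|A|\log N/N)$. The factor $\log N$ is absorbed by decreasing $c'$. ∎

## References

[Be] F. A. Behrend, *On sets of integers which contain no three terms in arithmetical progression*, Proc. Nat. Acad. Sci. USA 32 (1946), 331–332.

[Bk] A. Beker, *The Erdős–Moser sum-free set problem via improved bounds for $k$-configurations*, arXiv:2501.10203.

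[BS] T. F. Bloom and O. Sisask, *An improvement to the Kelley–Meka bounds on three-term arithmetic progressions*, arXiv:2309.02353.

[CS] E. Croot and O. Sisask, *A probabilistic technique for finding almost-periods of convolutions*, Geom. Funct. Anal. 20 (2010), 1367–1396.

[F] Y. Fei, *Improved almost-periodicity bounds and the Bogolyubov–Ruzsa lemma*, arXiv:2611.38354.

[FHHK] Y. Filmus, H. Hatami, K. Hosseini and E. Kelman, *Sparse graph counting and Kelley–Meka bounds for binary systems*, FOCS 2024; arXiv:2311.12248.

[GT] B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010), 1753–1850.

[H] K. Henriot, *On systems of complexity one in the primes*, arXiv preprint, 2014.

[HR] H. A. Helfgott and A. de Roton, *Improving Roth's theorem in the primes*, Int. Math. Res. Not. (2011).

[KM] Z. Kelley and R. Meka, *Strong bounds for 3-progressions*, FOCS 2023, 933–973.

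[O] OpenAI, *Quasipolynomial bounds for arithmetic progressions*, preprint, 23 September 2026, github.com/openai/math.

[R] R. Raghavan, *Improved bounds for 3-progressions*, arXiv:2603.27045.

[S1] T. Sanders, *Additive structures in sumsets*, arXiv:math/0605520.

[S2] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012).

[SS] T. Schoen and O. Sisask, *Roth's theorem for four variables and additive structures in sums of sparse sets*, arXiv:1408.2568.

[Sh] X. Shao, *Finding linear patterns of complexity one*, Int. Math. Res. Not. (2015).

[TV] T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

[Z] Y. Zhi, *Branch-sensitive density increments for $k$-configurations*, arXiv:2610.03750.
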